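\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Definition}[equation]{Definition}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sX}{\mathsf{X}}
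\newcommand{\sY}{\mathsf{Y}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Double affine Hecke algebras for Kac-Moody root systems]{Double affine Hecke algebras for Kac-Moody root systems: basic representation, PBW theorem and duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cH$ be the Iwahori-Hecke algebra of a symmetrizable Kac-Moody group over a local field. We extend the foundations of Cherednik's theory from affine Hecke algebras to $\cH$, although $\cH$ has no Coxeter presentation. First, we construct a faithful representation of $\cH$ by $q$-difference-reflection operators, in which the double coset basis is triangular for Muthiah's length function. Second, we construct the double affine Hecke algebra of the root system. It is built from two copies of $\cH$, satisfies a PBW theorem, and has an involution exchanging the two copies. For loop groups it is a triple affine Hecke algebra. Third, we diagonalize the Cherednik operators. Their eigenfunctions, the nonsymmetric Macdonald series, tend to the double coset basis of the spherical module as $q\to\infty$. In finite type all of these objects are Cherednik's.
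\end{abstract}

\maketitle

\section{Introduction}

Let $\bG$ be a split symmetrizable Kac-Moody group, with coweight lattice $P$, Weyl group $W$ and Tits cone $\cT\subset P$. Over a non-archimedean local field $\bG$ has an Iwahori-Hecke algebra $\cH$, constructed by Braverman, Kazhdan and Patnaik \cite{bkp} for loop groups and by Bardy-Panse, Gaussent and Rousseau \cite{bgr} in general. It is generated by the Hecke algebra $H$ of $W$ and by commuting elements $Y^\lambda$, $\lambda\in\cT$. It also has a double coset basis $\{T_x\}$ indexed by the semi-group $\cW_\cT=W\ltimes\cT$. Muthiah \cite{mut} developed this basis algebraically and introduced a length function $\ell_\varepsilon$ on $\cW_\cT$, depending on an infinitesimal $\varepsilon$. His aim was to reach the geometry of a double affine flag variety through $\cH$. We write $\ell_1$ for the value of $\ell_\varepsilon$ at $\varepsilon=1$, which was studied in \cite{mo}.

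If $\bG$ is finite-dimensional, then $\cH$ is an affine Hecke algebra, and it acts on the group algebra of $P$ by difference-reflection operators. This is Cherednik's basic representation \cite{cher,mac}. It describes the Hecke action on the equivariant $K$-theory of affine flag varieties, and it gives rise to the double affine Hecke algebra (DAHA) and the nonsymmetric Macdonald polynomials. It is defined by assigning an operator to each Coxeter generator. If $\bG$ is infinite-dimensional there is no affine simple reflection, so this definition is not available. In this paper we construct the basic representation and the DAHA for every symmetrizable $\bG$.

Throughout, $t^{-1}$ is the indeterminate that specializes to the order of the residue field, and $q$ is an independent parameter.

\subsection{The basic representation}
Let $M$ be the space of formal series $\sum f_\mu X^\mu$ whose exponents, together with all their $W$-translates, lie below finitely many coweights. The group $W\ltimes P$ acts on $M$ by
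\[
\pi^\lambda w\,(X^\mu)=q^{-(\lambda,w\mu)}X^{w\mu},
\]
where $(\ ,\ )$ is an invariant form. For a real coroot $\beta$ put $q_\beta=q^{(\beta,\beta)/2}$. The same formula permutes the monomials $q_\beta^nX^{-\beta}$, $n\in\ZZ$, which stand for the double affine roots. Call such a monomial positive if $n>0$, or if $n=0$ and $\beta>0$. For $x\in\cW_\cT$, let $\Inv(x)$ be the set of positive monomials $z$ such that $x^{-1}z$ is not positive. This set is usually infinite. Put $c(z)=(1-tz)/(1-z)$.

\begin{Theorem}\label{thm:A}
There is a faithful action of $\cH$ on $M$ in which $T_i$ acts by the Demazure-Lusztig operator $t^{-1}\bigl(1+c(X^{-\alpha_i})(s_i-1)\bigr)$, and every $T_x$ acts by an operator
\begin{equation}\label{eq:main}
t^{-\ell_1(x)}\prod_{z\in\Inv(x)}c(z)\cdot x\ +\ \sum_y b_{x,y}\,y .
\end{equation}
Here the $b_{x,y}$ are power series in the $X^{-\alpha_i}$, and $y$ runs over elements of $\cW_\cT$ satisfying both $\ell_\varepsilon(y)<\ell_\varepsilon(x)$ and $\ell_1(y)<\ell_1(x)$. On each element of $M$ the sum converges $t$-adically, coefficient by coefficient.
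\end{Theorem}

In particular the $Y^\lambda$ act by commuting difference-reflection operators. We call them the \emph{Cherednik operators} of $\bG$.

\subsection{The double affine Hecke algebra}
In Section \ref{sec:H} we define an algebra $\HH$ by imposing one rank one condition for each simple root. The definition does not mention $\cH$. It is immediate that $\HH$ contains $H$ and elements $\sX^\mu$, $\mu\in\cT$, which correspond to multiplication by $X^\mu$.

\begin{Theorem}\label{thm:B}
The inclusion of $H$ extends to an embedding $\cH\to\HH$, $Y^\lambda\mapsto\sY^\lambda$, with the following properties.
\begin{enumerate}
\item (PBW theorem) The elements of $\HH$ are exactly the sums $\sum\sX^\mu\sY^\lambda h_{\mu,\lambda}$, $h_{\mu,\lambda}\in H$, in which $\mu$, $\lambda$ and all their $W$-translates lie below finitely many coweights. The $h_{\mu,\lambda}$ are unique.
\item (Duality) There is a ring involution $\omega$ of $\HH$ with
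\[
\omega(\sX^\mu)=\sY^\mu,\qquad \omega(T_i)=T_i^{-1},\qquad \omega(q)=q^{-1},\qquad\omega(t)=t^{-1}.
\]
\item The subalgebra generated by $\cH$ and the $\sX^\mu$ acts on $M$, with $\cH$ acting as in Theorem \ref{thm:A} and $\sX^\mu$ acting by multiplication.
\end{enumerate}
\end{Theorem}

For semisimple $\bG$ we show in Section \ref{sec:finite} that $\HH$ is Cherednik's DAHA and $M$ is its basic representation. For a loop group, $\cH$ is already a version of the DAHA, so $\HH$ is one further affinization.

\subsection{Nonsymmetric Macdonald series and the double coset basis}
Write $\mu\in\cT$ as $u\lambda$, with $\lambda$ dominant and $u\in W$ of minimal length.

\begin{Theorem}\label{thm:C}
There is a unique $E_\mu\in M$ in which $X^\mu$ has coefficient $1$ and such that
\[
Y^\nu E_\mu=q^{-(\nu,\mu)}\,t^{-\langle u^{-1}\nu,\rho^\vee\rangle}E_\mu\qquad(\nu\in\cT).
\]
The $E_\mu$ form a topological basis of $M$. Their coefficients are rational functions of the parameters that are regular at $q=\infty$, and
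\[
E_\mu\big|_{q=\infty}=T_u(X^\lambda)=t^{-\langle\lambda,\rho^\vee\rangle}\,\omega(T_{u\pi^\lambda})\cdot1 .
\]
\end{Theorem}

Up to the normalizing factor and the inversion of $t$, the right side is the image of $T_{u\pi^\lambda}$ in the spherical module of $\cH$. In finite type this limit is due to Ion \cite{ion}.

\subsection{The method}
We write down the operator $\Psi$ that diagonalizes the Cherednik operators, and we define them by conjugation. The operator $\Psi$ is an ordered product, over all positive rational slopes, of copies of a single $H$-valued power series $D$. The series $D$ is a substitute for the intertwining operator of the missing longest element of $W$. For each simple root, $\Psi$ differs from its rank one analogue by a factor built from the rank one DAHA. This reduces the main assertions to rank one.

\subsection{Earlier work}
Etingof and Kirillov \cite{ek} defined $W$-invariant Macdonald polynomials in affine type $A$; see also \cite{rsv,shi}. In affine type, Cherednik \cite{cher2} constructed difference-elliptic operators attached to translations of level zero. We know of no earlier construction of Cherednik operators for the Tits cone, or of an algebra as in Theorem \ref{thm:B}, outside finite type. The absence of a longest element is also the main difficulty in the work on $R$-polynomials and bar operations for $\cH$ in \cite{mut2,hp,dlm}. The correction factor $C$ in Section \ref{sec:D} should be compared with the failure of involutivity found in \cite{dlm}.

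Several ideas are borrowed. Defining a Hecke algebra by rank one conditions follows Ginzburg, Kapranov and Vasserot \cite{gkv}. Passing from functions to $H^*$-valued functions is the Matsuo-Cherednik correspondence \cite{cher}, and $\Psi$ is an analogue of the self-dual series of van Meer and Stokman \cite{vms}. Products ordered by slope come from Kontsevich and Soibelman \cite{ks}, and five-term relations were brought into Macdonald theory by Garsia and Mellit \cite{gm}. The rank one DAHA and its symmetries are Cherednik's. We use subexpressions in the manner of Deodhar \cite{deo}.

\section{Preliminaries}

\subsection{Kac-Moody root data}
As in \cite{mut}, the simple coroots are $\alpha_i\in P$ and the simple roots are $\alpha_i^\vee$. We assume that both families are linearly independent. Fix a non-degenerate $W$-invariant rational symmetric form on $P$ with $(\alpha_i,\mu)=d_i\langle\mu,\alpha_i^\vee\rangle$ for positive integers $d_i$ (see \cite[Chapter 2]{kac}). Fix $\rho^\vee$ with $\langle\alpha_i,\rho^\vee\rangle=1$ for all $i$. We work over $\KK=\QQ(q^{1/N},t^{1/N})$, with $N$ sufficiently divisible.

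We write $\mu\le\nu$ if $\nu-\mu\in\sum\NN\alpha_i$. For $\beta\ge0$, let $|\beta|=\langle\beta,\rho^\vee\rangle$, and let $\supp\beta$ be the set of $i$ such that $\alpha_i$ occurs in $\beta$. Let $\Phi_+$ be the set of positive real coroots. The dominant translate of $\nu\in\cT$ is $\nu^+$. For dominant $\lambda$, let $W^\lambda$ be the set of minimal representatives for $W$ modulo the stabilizer of $\lambda$.

An \emph{$i$-string} is a coset of $\ZZ\alpha_i$. A subset of $P$ is \emph{bounded} if it lies below finitely many coweights, and \emph{$W$-bounded} if the union of its $W$-translates is bounded. A $W$-bounded set lies in $\cT$ and meets each $i$-string in a finite set. For dominant $\lambda$, the set
\[
\Pi(\lambda)=\{\nu\mid w\nu\le\lambda\text{ for all }w\in W\}
\]
is $W$-bounded. If it contains $\nu$, it contains the part of the $i$-string between $\nu$ and $s_i\nu$.

\begin{Lemma}\label{lem:norm}
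Let $\mu\le\nu\le\lambda$ with $\mu$ and $\lambda$ dominant. Then $(\nu,\nu)\ge(\mu,\mu)$. If equality holds, then $\nu$ and $\mu-\nu$ are dominant, and $\nu$ is fixed by $s_j$ for all $j\in\supp(\nu-\mu)$.
\end{Lemma}

\begin{proof}
If $\nu$ is dominant, then $(\nu,\nu)-(\mu,\mu)=(\nu-\mu,\nu+\mu)\ge0$. Equality forces $\mu$ and $\nu$ to be orthogonal to $\alpha_j$ for $j\in\supp(\nu-\mu)$, and the assertions follow.

If $\langle\nu,\alpha_j^\vee\rangle<0$, then $j\in\supp(\lambda-\nu)$, so $\nu+\alpha_j\le\lambda$. Moreover the norm of $\nu+\alpha_j$ is at most that of $\nu$. Repeating this, we reach a dominant $\nu'\le\lambda$, which proves the inequality. If equality held, $\nu'$ would be orthogonal to the last $\alpha_j$ added. The last step would then strictly decrease the norm, a contradiction.
\end{proof}

\subsection{The Iwahori-Hecke algebra}
Let $H$ be the Hecke algebra of $W$ over $\KK$, with $(T_i-t^{-1})(T_i+1)=0$, and let $H_i$ be the subalgebra generated by $T_i$. We use the anti-involution $T_w^*=T_{w^{-1}}$ and the trace $\tr(T_w)=\delta_{w,1}$, which satisfies $\tr(T_v^*T_w)=t^{-\ell(w)}\delta_{v,w}$. The \emph{bar involution} of $H$ inverts $q$, $t$ and the $T_i$.

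The algebra $\cH_P$ of Garland and Grojnowski \cite{gg} has basis $\{Y^\lambda T_w\mid\lambda\in P,\ w\in W\}$, with $Y^\lambda Y^\mu=Y^{\lambda+\mu}$ and
\begin{equation}\label{eq:bernY}
T_iY^\lambda-Y^{s_i\lambda}T_i=(t^{-1}-1)\frac{Y^\lambda-Y^{s_i\lambda}}{1-Y^{-\alpha_i}} .
\end{equation}
The algebra $\cH$ is the span of the basis elements with $\lambda\in\cT$. We need the following facts about its double coset basis. They are proved in \cite{bkp,bgr,mut}, and our signs and normalizations are those of the summary in \cite[Section 2]{mp}.
\begin{itemize}
\item[(H1)] For dominant $\lambda$ we have $T_{\pi^\lambda w}=t^{-\langle\lambda,\rho^\vee\rangle}Y^\lambda T_w$ and $\ell_1(\pi^\lambda w)=2\langle\lambda,\rho^\vee\rangle+\ell(w)$.
\item[(H2)] We have $T_{s_ix}=T_i^{\pm1}T_x$ and $\ell_1(s_ix)=\ell_1(x)\pm1$, with the sign $+$ exactly when $X^{-\alpha_i}\notin\Inv(x)$. In particular the sign is $+$ if $x=\pi^\nu w$ and $\langle\nu,\alpha_i^\vee\rangle<0$.
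\item[(H3)] The structure constants of the basis $\{T_x\}$ are polynomials in $t^{-1}$. Their values are non-negative integers when $t^{-1}$ is a prime power.
\end{itemize}
For $x=\pi^\nu w$ and $L=2\langle\nu^+,\rho^\vee\rangle$ one has $\ell_\varepsilon(x)=L+(\ell_1(x)-L)\varepsilon$, and these values are ordered lexicographically.

Define $\deg(Y^\nu T_w)=2\langle\nu,\rho^\vee\rangle+\ell(w)$.

\begin{Lemma}\label{lem:deg}
Every $Y^\nu T_w$ occurring in $T_x$ has degree at most $\ell_1(x)$. If equality holds and $\nu$ is dominant, then $x=\pi^\nu w$.
\end{Lemma}

\begin{proof}
Write $T_x=\sum n_{\nu,w}t^{-\langle\nu,\rho^\vee\rangle}Y^\nu T_w$. For sufficiently dominant $\lambda$, (H1) gives $T_{\pi^\lambda}T_x=\sum n_{\nu,w}T_{\pi^{\lambda+\nu}w}$. By (H3), we can specialize $t^{-1}$ to a prime power at which every non-zero $n_{\nu,w}$ is a positive integer.

As in \cite{mp}, let $\chi$ be the character of $\cH$ with $\chi(T_i)=t^{-1}$ and $\chi(Y^\nu)=t^{-\langle\nu,\rho^\vee\rangle}$. By (H1) and (H2), $\chi(T_x)=t^{-\ell_1(x)}$. Hence $t^{-\ell_1(x)}=\sum n_{\nu,w}t^{-\deg(Y^\nu T_w)}$. This proves the inequality. In the case of equality the sum has one term, and (H1) gives the last claim.
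\end{proof}

Let $\widehat\cH$ be the space of formal sums $\sum Y^\lambda h_\lambda$, $h_\lambda\in H$, with $W$-bounded support. It is an $H$-bimodule by \eqref{eq:bernY}.

\subsection{Demazure-Lusztig operators}
The formula
\begin{equation}\label{eq:DL}
tT_i=c(X^{-\alpha_i})\,s_i+1-c(X^{-\alpha_i})
\end{equation}
embeds $H$ in the twisted group algebra of $W$ over the rational functions in $X$ (see \cite{gkv}). The $X^\mu T_w$ are a basis of a subalgebra $\cH^X$, in which
\begin{equation}\label{eq:bernX}
T_iX^\mu-X^{s_i\mu}T_i=(t^{-1}-1)\frac{X^\mu-X^{s_i\mu}}{1-X^{\alpha_i}} .
\end{equation}
Since $T_i^{-1}=tT_i+t-1$, the bar involution extends to a ring isomorphism
\begin{equation}\label{eq:XtoY}
\cH^X\to\cH_P,\qquad X^\mu\mapsto Y^\mu .
\end{equation}

Rational functions will be expanded as series in the $X^{-\alpha_i}$. For $\beta\in\Phi_+$, both $c(X^{-\beta})$ and $c(X^\beta)$ are invertible power series, and $1-c(X^{-\beta})$ is divisible by $X^{-\beta}$.

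The algebra $H$ acts on the space $M$ of series with $W$-bounded support, and it preserves the series supported in $\Pi(\lambda)$. Let $f$ be such a series, and let $\nu\in W\lambda$ satisfy $\langle\nu,\alpha_i^\vee\rangle\ge0$. By \eqref{eq:DL}, $(T_if)_\nu=t^{-1}f_{s_i\nu}$. Therefore
\begin{equation}\label{eq:lead}
(T_w^*f)_\lambda=t^{-\ell(w)}f_{w\lambda}\qquad(w\in W).
\end{equation}
Similarly, for $u\in W^\lambda$ the only term of $T_u(X^\lambda)$ with exponent in $W\lambda$ is $X^{u\lambda}$.

\subsection{The quantum torus}\label{sec:torus}
We also write $Y^\lambda$ for the shift operator $t^{-\langle\lambda,\rho^\vee\rangle}\pi^\lambda$, so that $Y^\lambda X^\mu=q^{-(\lambda,\mu)}X^\mu Y^\lambda$. Let $\cD$ be the algebra of series in the $X^\mu Y^\lambda$ in which $\mu$ and $\lambda$ run over bounded sets. For $v=(m,n)\in\ZZ^2$ put
\[
Z_v^\mu=q^{-mn(\mu,\mu)/2}X^{m\mu}Y^{n\mu}.
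\]
Then $Z_v^\mu Z_v^\nu=Z_v^{\mu+\nu}$. So for non-zero $v\in\NN^2$, a series $f(Z)$ with bounded support gives an element $f(Z_v)\in\cD$. We use three symmetries of $\cD$.
\begin{itemize}
\item The ring involution $\omega_0$ inverts $q$ and $t$ and exchanges $X^\mu$ with $Y^\mu$. It sends $Z_{(m,n)}$ to $Z_{(n,m)}$.
\item The endomorphism $\tau$ fixes $X^\mu$ and sends $Y^\lambda$ to $Z_{(1,1)}^\lambda$. It sends $Z_{(m,n)}$ to $Z_{(m+n,n)}$.
\item The Gaussian $\gamma$ multiplies the monomial $X^\mu$ by $\gamma_\mu=q^{-(\mu,\mu)/2}t^{-\langle\mu,\rho^\vee\rangle}$. Conjugation by $\gamma$ sends $Z_{(m,n)}$ to $Z_{(m,m+n)}$.
\end{itemize}
We order the primitive vectors $(m,n)\in\NN^2$ by their slope $n/m$. Unless stated otherwise, $\prod_v$ is the product over primitive $v=(m,n)$ with $m,n\ge1$, with slopes increasing from left to right.

\section{The rank one case}\label{sec:rankone}

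In this section we fix $i$ and write $\alpha=\alpha_i$, $s=s_i$, $T=T_i$ and $p=q^{d_i}$. We allow exponents in $P'=P+\ZZ\alpha/2$. Put $\zeta_v=Z_v^{\alpha/2}$ and $z_v=Z_v^{-\alpha}$. Then $\zeta_v\zeta_{v'}=p^{\det(v,v')/4}\zeta_{v+v'}$. We abbreviate
\[
\xi=X^{\alpha/2},\qquad x=X^{-\alpha},\qquad\eta=Y^{\alpha/2},\qquad y=Y^{-\alpha},
\]
so that $\eta x=px\eta$.

\subsection{A product over slopes}
For a monomial $\kappa$ in $p$ and $t$, let $g_n(\kappa)=\prod_{j=1}^n\frac{1-p^{j-1}\kappa}{1-p^j}$ and
\[
\Gamma_\kappa(z)=\Gamma_\kappa(z;p)=\sum_{n\ge0}g_n(\kappa)z^n=\exp\sum_{n\ge1}\frac{1-\kappa^n}{1-p^n}\frac{z^n}{n},\qquad
\Delta_\kappa=(1-z)\Gamma_\kappa\Gamma_{p/\kappa}.
\]
The exponential formula gives
\begin{equation}\label{eq:gamma}
\frac{\Gamma_\kappa(z)}{\Gamma_\kappa(pz)}=\frac{1-\kappa z}{1-z},\qquad
\Gamma_\kappa=(1-\kappa z)\Gamma_{p\kappa},\qquad
\overline{\Gamma_\kappa}\,\Gamma_{1/\kappa}=\frac{1-z/\kappa}{1-z},\qquad
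\overline{\Delta_\kappa}=\Delta_\kappa^{-1}.
\end{equation}
Define
\[
\psi_\kappa=\sum_{n\ge0}x^n\psi_{\kappa,n},\qquad
\psi_{\kappa,n}=g_n(\kappa)\prod_{j=1}^n\frac{1-p^{1-j}y/\kappa}{1-p^{-j}y},\qquad
F_\kappa=\Gamma_\kappa(x)^{-1}\psi_\kappa .
\]
Note that $F_\kappa-1$ is a power series divisible by $xy$.

\begin{Lemma}\label{lem:conj}
If $(\kappa,\kappa',B)$ is one of $(\kappa,\kappa,1)$, $(pt,t,-t^{-1})$ and $(t,pt,-t)$, then
\[
F_\kappa(\eta+B\eta^{-1})F_{\kappa'}^{-1}=\eta+B\,\Delta_\kappa(x)^{-1}\eta^{-1}\Delta_{\kappa'}(x).
\]
Moreover $F_\kappa$ is fixed by the $\KK$-linear anti-automorphism exchanging $X^\mu$ and $Y^\mu$.
\end{Lemma}

\begin{proof}
From the definition we have
\begin{align*}
(1-p^n)(1-p^{-n}y)\psi_{\kappa,n}&=(1-p^{n-1}\kappa)(1-p^{1-n}y/\kappa)\psi_{\kappa,n-1},\\
(1-y/\kappa)(\psi_{p\kappa,n}-\psi_{p\kappa,n-1})&=(p^n-p^{-n}y/\kappa)\psi_{\kappa,n}.
\end{align*}
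These are the coefficients of $x^n$ in the identities
\begin{align*}
(1-x)\psi_\kappa(\eta+\eta^{-1})&=\bigl((1-\kappa x)\eta+(1-x/\kappa)\eta^{-1}\bigr)\psi_\kappa,\\
(1-x)\psi_{p\kappa}(\eta-\kappa^{-1}\eta^{-1})&=(\eta-\kappa^{-1}\eta^{-1})\psi_\kappa .
\end{align*}
By \eqref{eq:gamma}, they give the formula of the lemma for the triples $(\kappa,\kappa,1)$ and $(p\kappa,\kappa,-\kappa^{-1})$.

The only series $1+\sum_{n\ge1}x^nf_n(y)$ that commutes with $\eta+\eta^{-1}$ is $1$. So the formula for $(\kappa,\kappa,1)$ determines $F_\kappa$ among such series. Since $\Delta_\kappa=\Delta_{p/\kappa}$, we get $F_\kappa=F_{p/\kappa}$. The triple $(p/t,1/t,-t)$ now gives the remaining case. Finally, \eqref{eq:gamma} shows that
\[
F_\kappa=\Gamma_\kappa(x)^{-1}\Bigl(\sum_{n,k\ge0}g_n(\kappa)g_k(p/\kappa)p^{-nk}x^ny^k\Bigr)\Gamma_{p/\kappa}(y)^{-1}.
\]
So the anti-automorphism sends $F_\kappa$ to $F_{p/\kappa}=F_\kappa$.
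\end{proof}

\begin{Proposition}\label{prop:product}
We have $F_\kappa=\prod_v\Delta_\kappa(z_v)$.
\end{Proposition}

\begin{proof}
Write $\Delta_v=\Delta_\kappa(z_v)$ and $\sigma_v=\zeta_v+\zeta_v^{-1}$. For $v,v'\in\NN^2$ with $\det(v,v')=1$, let $F^{v,v'}$ be the image of $F_\kappa$ under $\xi\mapsto\zeta_v$, $\eta\mapsto\zeta_{v'}$. By Lemma \ref{lem:conj}, conjugation by $F^{v,v'}$ acts as follows:
\[
\sigma_{v'}\mapsto\zeta_{v'}+\Delta_v^{-1}\zeta_{v'}^{-1}\Delta_v,\qquad
\zeta_v+\Delta_{v'}\zeta_v^{-1}\Delta_{v'}^{-1}\mapsto\sigma_v .
\]
Let $w=v+v'$ and $\{A,B\}=(p^{1/4}AB-p^{-1/4}BA)/(p^{1/2}-p^{-1/2})$. Then $\{\sigma_w,\zeta_v^{\pm1}\}=\zeta_{v'}^{\mp1}$ and $\{\zeta_w^{\pm1},\sigma_v\}=\zeta_{v'}^{\pm1}$. Conjugation by $\Delta_wF^{w,v'}$ sends $\sigma_{v'}$ to
\[
\Delta_w\zeta_{v'}\Delta_w^{-1}+\zeta_{v'}^{-1}=\{\sigma_w,\ \zeta_v+\Delta_w\zeta_v^{-1}\Delta_w^{-1}\}.
\]
Conjugation by $F^{v,w}$ sends this to
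\[
\{\zeta_w+\Delta_v^{-1}\zeta_w^{-1}\Delta_v,\ \sigma_v\}=\zeta_{v'}+\Delta_v^{-1}\zeta_{v'}^{-1}\Delta_v .
\]
By the uniqueness noted in the previous proof, $F^{v,v'}=F^{v,w}\Delta_wF^{w,v'}$. Iterate this, starting from $v=(1,0)$ and $v'=(0,1)$. Every primitive vector with positive entries occurs exactly once as $w$. Since $F^{v,v'}-1$ is divisible by $z_{v+v'}$, the iteration converges to the stated product.
\end{proof}

Put $\Psi_+=\Gamma_t(x)F_t=\psi_t$ and $\Psi_-=\Gamma_t(x)F_{pt}=(1-tx)\psi_{pt}$. If $m=\langle\mu,\alpha^\vee\rangle$, then $y$ acts on the monomial $X^\mu$ by $p^mt$. For $m\ge0$ and $m\ge1$ respectively, we obtain
\begin{equation}\label{eq:rogers}
\begin{aligned}
\Psi_+(X^\mu)&=\sum_{n=0}^m\frac{g_n(t)g_{m-n}(t)}{g_m(t)}X^{\mu-n\alpha},\\
\Psi_-(X^\mu)&=(1-tx)\sum_{n=0}^{m-1}\frac{g_n(pt)g_{m-1-n}(pt)}{g_{m-1}(pt)}X^{\mu-n\alpha}.
\end{aligned}
\end{equation}

\subsection{The rank one DAHA}
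In a commuting variable $Z$, put $\zeta=Z^{\alpha/2}$ and
\[
\sigma=\zeta+\zeta^{-1},\qquad\delta=\zeta-\zeta^{-1},\qquad u=\zeta-t\zeta^{-1},\qquad\bar u=\zeta-t^{-1}\zeta^{-1}.
\]
Let $\Lambda$ be the ring of $s$-invariant Laurent polynomials in $Z$. It contains $u\bar u$. Consider the algebra of matrices, with rows and columns indexed by the signs $+,-$,
\[
V=(V_{ab})=\begin{pmatrix}\Lambda&\bar u\Lambda\\ u\Lambda&\Lambda\end{pmatrix}.
\]
Its image $\overline V$ under the bar involution has $u$ and $\bar u$ exchanged.

Let $e_+,e_-\in H_i$ be the idempotents on which $T$ acts by $t^{-1}$ and $-1$. They are fixed by $*$ and by the bar involution. With $Z=X$, formula \eqref{eq:DL} gives
\begin{equation}\label{eq:idem}
e_+=\frac{t}{1+t}(1+s)\frac{\bar u}{\delta},\qquad e_-=\frac1{1+t}\,\frac u\delta(1-s).
\end{equation}
Their images in the Laurent polynomials are $\Lambda$ and $u\Lambda$. The two families in \eqref{eq:rogers} are bases of these two spaces.

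Let $\cD_i$ be the algebra generated by the $X^\mu$, the shifts $Y^\lambda$, and the rational functions of $x$. The algebra $\cD_i\rtimes\langle s\rangle$ is a free left $\cD_i$-module on $e_+,e_-$, so we identify it with $\cD_i\otimes H_i$. The \emph{matrix} $(A_{ab})$ of an element $A$ is defined by $e_aA=\sum_bA_{ab}e_b$ with $A_{ab}\in\cD_i$. This is an injective algebra homomorphism, and we identify $A$ with its matrix. Entries are expanded as series in $x$.

\begin{Definition}
Let $\cA_i\subset\cD_i\rtimes\langle s\rangle$ be the subalgebra generated by $T$, $s\eta$, the $X^\mu$, and the $Y^\nu$ with $(\nu,\alpha)=0$. Let $\cA_i^{ab}=\{A_{ab}\mid A\in\cA_i\}$.
\end{Definition}

This is Cherednik's DAHA of semisimple rank one. It is graded by the pairs formed by the $i$-string of the $X$-exponent and the $i$-string of the $Y$-exponent. Since $e_\pm\in\cA_i$, a matrix lies in $\cA_i$ if and only if each entry lies in the corresponding $\cA_i^{ab}$.

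Let $\cH_i$ be the algebra generated by $T$ and the $Y^\lambda$, $\lambda\in P'$, subject to \eqref{eq:bernY}. For $k\in\cH_i$, define a matrix $\varrho_i(k)$ of Laurent polynomials in $Y$ by $e_ak=\sum_b\varrho_i(k)_{ab}e_b$. By \eqref{eq:idem} and \eqref{eq:XtoY},
\begin{equation}\label{eq:matrices}
\xi=\frac1{1+t}\begin{pmatrix}t\sigma&t\bar u\\ u&\sigma\end{pmatrix}(X),\qquad
\varrho_i(Y^{\alpha/2})=\frac1{1+t}\begin{pmatrix}\sigma&u\\ t\bar u&t\sigma\end{pmatrix}(Y).
\end{equation}
Hence $T$ and the $X^\mu$ generate $V(X)$, and $\varrho_i(\cH_i)=\overline V(Y)$. Put
\[
D_i=\Delta_te_++\Delta_{pt}e_-,\qquad\Psi_i=\Psi_+e_++\Psi_-e_-=\Gamma_t(x)\prod_vD_i(z_v),
\]
where now $e_\pm$ stand for the two diagonal matrix units. Let $\Psi_i^{<v}$ and $\Psi_i^{\le v}$ be the partial products, including the factor $\Gamma_t(x)$. Since $\Delta_{pt}/\Delta_t=\bar u/u$, we have
\begin{equation}\label{eq:flip}
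D_iVD_i^{-1}=\overline V .
\end{equation}

\begin{Lemma}\label{lem:theta-i}
The map $\theta_i(k)=\Psi_i\varrho_i(k)\Psi_i^{-1}$ is an embedding $\cH_i\to\cA_i$ that is the identity on $H_i$. We have $\cA_i=\sum_\mu X^\mu\theta_i(\cH_i)$.
\end{Lemma}

\begin{proof}
The map fixes $T$ and the $Y^\nu$ with $(\nu,\alpha)=0$. We claim that $\theta_i(Y^{\alpha/2})=tTs\eta$. Take $Z=X$ and $r=\bar u/u$. From \eqref{eq:idem} and $s\eta=t^{-1}\eta^{-1}s$ we get
\[
(1+t)e_+\,tTs\eta=\frac u\delta\eta+\frac{\bar u}\delta\eta^{-1}s,\qquad
(1+t)e_-\,tTs\eta=t\frac u\delta\eta-\frac u\delta\eta^{-1}s .
\]
Since $se_+=e_+$ and $se_-=-tre_-$, the matrix of $(1+t)\,tTs\eta$ is
\[
\frac u\delta\begin{pmatrix}\eta+r\eta^{-1}&\eta-tr\eta^{-1}r\\ t\eta-\eta^{-1}&t\eta+t\eta^{-1}r\end{pmatrix}.
\]
On the other hand, conjugation by $\Gamma_t(x)$ sends $\eta$ to $(u/\delta)\eta$, and it sends $\Delta_t(x)^{-1}\eta^{-1}\Delta_t(x)$ to $(\bar u/\delta)\eta^{-1}$. So Lemma \ref{lem:conj} and \eqref{eq:matrices} give the same matrix for $(1+t)\theta_i(Y^{\alpha/2})$. This proves the claim. The last assertion holds because $T$ and $s\eta$ can both be moved to the right of a Laurent polynomial in $X$.
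\end{proof}

Let $\Xi_i=\Psi_i\,\overline{\Gamma_t}(y)^{-1}$, and let $\omega_0$ act on matrices entrywise. Since $\overline{D_i}=D_i^{-1}$ and $\omega_0$ reverses the order of the slopes, $\omega_0(\Xi_i)=\Xi_i^{-1}$. Therefore $\omega_i(A)=\Xi_i\,\omega_0(A)\,\Xi_i^{-1}$ is an involution.

\begin{Proposition}\label{prop:slopes}
The algebra $\cA_i$ is stable under $\omega_i$ and $\tau$. For every primitive $v\ne(0,1)$ in $\NN^2$ it contains $\cM_v=\Psi_i^{\le v}\,V(Z_v)\,(\Psi_i^{\le v})^{-1}$.
\end{Proposition}

\begin{proof}
By \eqref{eq:flip}, $\cM_v=\Psi_i^{<v}\,\overline V(Z_v)\,(\Psi_i^{<v})^{-1}$ for $v\ne(1,0)$. We use this formula to define $\cM_{(0,1)}=\theta_i(\cH_i)$. We have $\Xi_i\,\omega_0(\Psi_i^{\le(m,n)})=\Psi_i^{<(n,m)}$, and hence $\omega_i(\cM_{(m,n)})=\cM_{(n,m)}$. Since $\cM_{(1,0)}$ and $\cM_{(0,1)}$ generate $\cA_i$, the algebra $\cA_i$ is stable under $\omega_i$.

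The map $\tau$ extends to an automorphism of $\cD_i\rtimes\langle s\rangle$ that fixes $s$ and $e_\pm$, so it acts on matrices entrywise. It sends each generator of $\cA_i$ into $\cA_i$. Moreover $\tau(\cM_{(m,n)})=\cM_{(m+n,n)}$. By the Euclidean algorithm, every $\cM_v$ is obtained from $\cM_{(1,0)}$ by applying $\omega_i$ and $\tau$.
\end{proof}

\section{The algebra $\HH$ and the Cherednik operators}\label{sec:H}

\subsection{A substitute for the longest element}
We consider $H$-valued series in a variable $Z$ that commutes with $H$. Let $\cG$ be the set of series $1+\sum_{\beta>0}h_\beta Z^{-\beta}$ such that $h_\beta$ is a linear combination of those $T_w$ for which
\[
\ell(w)<2|\beta|\qquad\text{and}\qquad w\in\langle s_j\mid j\in\supp\beta\rangle .
\]
Call $U\in\cG$ \emph{$i$-symmetric} if its part on the $i$-string through $0$ is $1$, and its part on each $i$-string lies in $\bigoplus_{a,b}V_{ab}\otimes e_aHe_b$. Both $\cG$ and its subset of $i$-symmetric elements are groups. Both are closed under binomial powers with exponent in $\KK$, and $\cG$ is closed under the bar involution.

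For an element $A$ of the twisted group algebra, let $\co(A)$ be the coefficient of $1\in W$. Define
\[
S(X)=\sum_{w\in W}t^{\ell(w)}\co(T_w)\otimes T_w,\qquad\text{so that}\qquad\tr(S^*h)=\co(h)\quad(h\in H).
\]

\begin{Lemma}\label{lem:S}
The sum converges to an element of $\cG$. For each $i$ we have $S=US_i$, where $S_i=(\bar ue_++ue_-)/\delta$ and $U$ is $i$-symmetric.
\end{Lemma}

\begin{proof}
For $v\in W$, formula \eqref{eq:DL} gives
\begin{equation}\label{eq:step}
v\cdot tT_j=c(X^{-v\alpha_j})\,vs_j+\bigl(1-c(X^{-v\alpha_j})\bigr)v .
\end{equation}
So $t^{\ell(w)}\co(T_w)$ is a sum over the subexpressions, with product $1$, of a reduced word for $w$. Fix one of them, and let $\beta_1,\dots,\beta_r$ be the coroots $v\alpha_j$ at the omitted letters. Its contribution is a power series divisible by the product of the $X^{-\beta_k}$ with $\beta_k>0$.

Let $w_k$ be the product of the word with the first $k$ omitted letters removed. Then $w_0=w$, $w_r=1$ and $w_{k-1}=s_{\beta_k}w_k$. Every tail of the word is reduced, so $w_{k-1}^{-1}\beta_k<0$. Thus $w_{k-1}<w_k$ in the Bruhat order whenever $\beta_k<0$. It follows that $w$ lies in the parabolic subgroup given by the supports of the positive $\beta_k$, and that
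\[
\ell(w)\le\sum_{\beta_k>0}\ell(s_{\beta_k})\le\sum_{\beta_k>0}(2|\beta_k|-1).
\]
This proves that $S\in\cG$. It also shows that only $w=1,s_i$ contribute to the $i$-string through $0$. Their contribution is $S_i$.

Let $\cO$ be the ring of Laurent polynomials in $X$ localized at the $s_i$-invariant elements $(1-X^{-\beta})(1-X^{-s_i\beta})$, for $\beta\in\Phi_+\setminus\{\alpha_i\}$. Then $\cO H_i$ is a ring. We claim that each $h\in H$ has the form $\sum h_vv$ with $h_v\in\cO H_i$, where $v$ runs over the elements with $v^{-1}\alpha_i>0$. It suffices to check that such sums are stable under right multiplication by $T_j$. If $v\alpha_j=\alpha_i$, then $vT_j=T_iv$. Otherwise $v\alpha_j\ne\pm\alpha_i$ and $(vs_j)^{-1}\alpha_i>0$, and we use \eqref{eq:step}.

The projection $h\mapsto h_1$ onto the span of $1$ and $s_i$ is a map of $H_i$-bimodules. By \eqref{eq:matrices}, $e_ah_1e_b=fe_b$, where $f$ is an element of $V_{ab}$ divided by a product of the above invariant elements. So $\co(e_ahe_b)=f\co(e_b)$, and the expansion of $f$ lies in $V_{ab}$ on each $i$-string. By \eqref{eq:idem}, $\co(e_+)$ and $\co(e_-)$ are non-zero multiples of $\bar u/\delta$ and $u/\delta$. Hence, for $U=SS_i^{-1}$, every coordinate of $e_aUe_b$ lies in $V_{ab}$ on each string. The extreme exponents of an element of $V_{ab}$ on a string are exchanged by $s_i$. So the exponents of $U$ satisfy $\nu\le0$ and $s_i\nu\le0$, and there are finitely many on each string. Thus $U$ is $i$-symmetric.
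\end{proof}

\subsection{The series $D$}\label{sec:D}
Define
\[
\Gamma=\prod_{\beta\in\Phi_+}\Gamma_t(Z^{-\beta};q_\beta),\qquad
D_\circ=\Gamma\prod_{\beta\in\Phi_+}\Gamma_{1/t}(Z^{-\beta};q_\beta)\cdot S^{-1},
\]
and
\[
C=\overline{D_\circ}\,D_\circ,\qquad D=D_\circ\,C^{1/(q-1)}\in\cG .
\]
Since $s_i$ permutes $\Phi_+\setminus\{\alpha_i\}$, we have $\Gamma=G_i\cdot\Gamma_t(Z^{-\alpha_i};q^{d_i})$, with $G_i$ scalar and $i$-symmetric.

\begin{Proposition}\label{prop:D}
The series $D$ has the following properties.
\begin{enumerate}
\item For each $i$ we have $D=D_iU_i$, with $U_i$ an $i$-symmetric series.
\item $\overline D=D^{-1}$.
\item The series $\Gamma$ and $D$ are regular at $q=\infty$, with values $1$ and $S^{-1}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By \eqref{eq:gamma}, $\Gamma_t\Gamma_{1/t}S_i^{-1}=D_i$. So Lemma \ref{lem:S} gives $D_\circ=D_iU$ with $U$ $i$-symmetric. By \eqref{eq:flip}, $C=(D_i^{-1}\overline UD_i)U$ is $i$-symmetric too. This proves (1).

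We have $\overline C=D_\circ CD_\circ^{-1}$. Therefore $\overline DD=C\cdot C^{q/(1-q)}\cdot C^{1/(q-1)}=1$, which is (2).

The coefficients $g_n(t^{\pm1})$ with $n\ge1$ vanish at $p=\infty$. By \eqref{eq:gamma}, $C$ does not depend on $q$. This gives (3).
\end{proof}

\subsection{Regular operators}
An \emph{operator} $A$ is a linear map $h\mapsto h\cdot A$ from $H$ to the space of series $\sum X^\mu Y^\lambda\otimes h_{\mu,\lambda}$, with $h_{\mu,\lambda}\in H$. We require that the $X$-exponents and the $Y$-exponents that occur, for all $h$ together, form bounded sets. We extend $A$ by left $\cD$-linearity and set $h\cdot(AB)=(h\cdot A)\cdot B$. Thus operators form an algebra of matrices over $\cD$. We need three kinds.
\begin{itemize}
\item An $H$-valued series $\sum d_j\otimes h_j$ in $X$ and $Y$ gives the operator $h\mapsto\sum d_j\otimes h_j^*h$. This respects products, and we identify the series with the operator.
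\item For $k\in\widehat\cH$, the operator $\varrho(k)$ sends $h$ to $hk$, written in the form $\sum Y^\lambda\otimes h_\lambda$. The map $\varrho$ is multiplicative on $\cH$. We identify $H$ with $\varrho(H)$. It commutes with operators of the first kind.
\item For $\mu\in\cT$, the operator $\sX^\mu$ sends $h$ to $hX^\mu\in\cH^X$, written in the form $\sum X^\nu\otimes h_\nu$.
\end{itemize}

An \emph{$i$-component} of an operator is its part with $X$-exponents in one given $i$-string and $Y$-exponents in another. Note that $\cA_i\otimes_{H_i}H$ is a subspace of $\cD_i\otimes H$, and is a left $\cA_i$-module.

\begin{Definition}
An operator is \emph{$i$-regular} if each of its $i$-components is a map of left $H_i$-modules $H\to\cA_i\otimes_{H_i}H$. Equivalently, each $i$-component maps $e_aH$ into $\bigoplus_b\cA_i^{ab}\otimes e_bH$. The \emph{double affine Hecke algebra} $\HH$ consists of the operators that are $i$-regular for every $i$.
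\end{Definition}

An $i$-component of a product is a finite sum of products of $i$-components. So the $i$-regular operators form an algebra, and $\HH$ is an algebra. It contains $H$ and the $\sX^\mu$, because $\cH^X\subset\cA_i\otimes_{H_i}H$.

\begin{Lemma}\label{lem:shifts}
The set of $Y$-exponents of an element $A\in\HH$ is $W$-stable, and hence $W$-bounded.
\end{Lemma}

\begin{proof}
Let $B\in\cA_i\otimes_{H_i}H$ be an $i$-component of $h\cdot A$. The corresponding component of $(T_ih)\cdot A$ is $T_iB$. By \eqref{eq:DL}, $s_iB$ is a combination of $B$ and $T_iB$ with coefficients in $\KK(X^{-\alpha_i})$. The $Y$-exponents of $s_iB$ are the reflections of those of $B$.
\end{proof}

\subsection{The Cherednik operators}
Define
\begin{equation}\label{eq:Psi}
F=\prod_vD(Z_v),\qquad\Psi=\Gamma(X)F,\qquad\theta(k)=\Psi\varrho(k)\Psi^{-1},\qquad\sY^\lambda=\theta(Y^\lambda).
\end{equation}
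Only finitely many factors of $F$ contribute to each coefficient. The map $\theta$ is an algebra embedding on $\cH$, and it is the identity on $H$.

\begin{Proposition}\label{prop:factor}
For each $i$ we have $\Psi=K_i\Psi_i$, where $K_i$ and $K_i^{-1}$ are $i$-regular. Consequently $\theta(\widehat\cH)\subset\HH$.
\end{Proposition}

\begin{proof}
Substitute $D=D_iU_i$ in \eqref{eq:Psi} and move the rank one factors to the right. This gives
\begin{equation}\label{eq:factor}
\Psi=G_i(X)\prod_vK_{i,v}\cdot\Psi_i,\qquad K_{i,v}=\Psi_i^{\le v}\,U_i(Z_v)\,(\Psi_i^{\le v})^{-1}.
\end{equation}
By Proposition \ref{prop:slopes}, the operators $G_i(X)^{\pm1}$ and $K_{i,v}^{\pm1}$ are $i$-regular. For $v=(m,n)$, the non-zero $i$-components of $K_{i,v}^{\pm1}-1$ lie on the strings of $-m\beta$ and $-n\beta$, with $\beta>0$ and $\beta\notin\ZZ\alpha_i$. So only finitely many factors contribute to each $i$-component of the product, or of its inverse. This proves the first claim.

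On each $i$-string, $\varrho(k)$ maps $e_aH$ into $e_a\cH_P\subset\bigoplus_b\overline V_{ab}(Y)\otimes e_bH$. By Lemma \ref{lem:theta-i}, $\Psi_i\varrho(k)\Psi_i^{-1}$ is $i$-regular. Conjugating by $K_i$ gives the second claim.
\end{proof}

\begin{Remark}
The algebra $\HH$ does not depend on $D$. Suppose $\Psi'$ is built from another series satisfying Proposition \ref{prop:D}(1). Then $\Psi'\Psi^{-1}$ is a unit of $\HH$ by Proposition \ref{prop:factor}. So $\theta$ is independent of this choice up to an inner automorphism.
\end{Remark}

\section{The PBW theorem, duality and triangularity}

\subsection{The PBW theorem}
Let $A\in\HH$. By Lemma \ref{lem:shifts}, the coefficient of $X^\mu$ in $h\cdot A$ is an element $A_\mu(h)\in\widehat\cH$.

\begin{Lemma}\label{lem:top}
Let $\mu$ be a maximal $X$-exponent of $A\in\HH$. Then $\mu$ is dominant. If $s_i\mu=\mu$, then $A_\mu(T_ih)=T_iA_\mu(h)$ for all $h\in H$.
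\end{Lemma}

\begin{proof}
Let $B\ne0$ be an $i$-component of $h\cdot A$ whose $X$-exponents lie on the string of $\mu$. By Lemma \ref{lem:theta-i}, it is a finite sum $\sum_\nu X^\nu(\theta_i\otimes1)(k_\nu)$, with $\nu$ on this string and $k_\nu\in\cH_i\otimes_{H_i}H$. Since $\Psi_i\equiv1$ modulo $X^{-\alpha_i}$, we have $(\theta_i\otimes1)(k)\equiv k$ modulo $X^{-\alpha_i}$.

Let $\nu_0$ be the largest of the elements $\nu$ and $s_i\nu$ with $k_\nu\ne0$. Then $\langle\nu_0,\alpha_i^\vee\rangle\ge0$, and the $X$-exponents of $B$ are at most $\nu_0$. If $k_{\nu_0}\ne0$, then $X^{\nu_0}$ occurs in $B$. Otherwise, by \eqref{eq:bernX}, it occurs in $T_iB$ with coefficient $T_ik_{s_i\nu_0}$. In both cases $\nu_0$ is an $X$-exponent of $A$, so $\nu_0\le\mu$.

If we choose $B$ so that $X^\mu$ occurs in it, then $\nu_0=\mu$, so $\langle\mu,\alpha_i^\vee\rangle\ge0$. If $s_i\mu=\mu$, then $\nu_0=\mu$ for every $B$, and $B=X^\mu(\theta_i\otimes1)(k_\mu)$. The coefficients of $X^\mu$ in $B$ and $T_iB$ are then $k_\mu$ and $T_ik_\mu$.
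\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
Consider a sum $\sum_\nu\sX^\nu\theta(k_\nu)$, where the $\nu$ and the supports of the $k_\nu\in\widehat\cH$ all lie in one $W$-bounded set. We may take this set to be a union of sets $\Pi(\lambda)$. Multiplication by $T_j$ moves exponents along the $j$-strings of this set, and these are finite. So, for fixed $h$, only finitely many $\nu$ contribute to a given $i$-component of the image of $h$. Hence the sum converges, and it lies in $\HH$ by Proposition \ref{prop:factor}.

Let $\mu$ be dominant and $A'=\sum_{u\in W^\mu}\sX^{u\mu}\theta(k_u)$. The $X$-exponents of $A'$ are at most $\mu$. Since $\theta(k)-\varrho(k)$ has only negative $X$-exponents, we have
\[
A'_\mu(T_v^*)=\sum_uh_{v,u}k_u\qquad(v\in W^\mu),
\]
where $h_{v,u}\in H$ is the coefficient of $X^\mu$ in $T_v^*X^{u\mu}$. By \eqref{eq:bernX}, $h_{v,u}=0$ unless $u\le v$, and $h_{u,u}=T_u^*$ is invertible. So the values $A'_\mu(T_v^*)$ can be prescribed arbitrarily, and they determine the $k_u$. Applying this to a maximal orbit proves uniqueness.

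Now let $A\in\HH$, and let $\Omega$ be the union of the $\Pi(\lambda^+)$ over the $Y$-exponents $\lambda$ of $A$. Let $\mu$ be an $X$-exponent of $A$ with $\langle\mu,\rho^\vee\rangle$ maximal. By Lemma \ref{lem:top}, $\mu$ is dominant, and both $A_\mu$ and $A'_\mu$ are determined by their values on the $T_v^*$ with $v\in W^\mu$. So we can choose the $k_u$, supported in $\Omega$, such that $(A-A')_\mu=0$. The $Y$-exponents of $A-A'$ still lie in $\Omega$, by Lemma \ref{lem:shifts}, and any new $X$-exponent is smaller than $\mu$. Repeating this step expresses $A$ as a convergent sum of the required form.
\end{proof}

\subsection{Duality}
\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Extend $\omega_0$ to operators as follows: if $\bar h\cdot A=\sum d_j\otimes h_j$, then $h\cdot\omega_0(A)=\sum\omega_0(d_j)\otimes\overline{h_j}$. This is a ring involution. It sends $T_i$ to $T_i^{-1}$, and by \eqref{eq:XtoY} it sends $\sX^\mu$ to $\varrho(Y^\mu)$. By Proposition \ref{prop:D}(2), $\omega_0(F)=F^{-1}$. Hence $\Xi=\Gamma(X)F\,\overline\Gamma(Y)^{-1}$ satisfies $\omega_0(\Xi)=\Xi^{-1}$, and
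\[
\omega(A)=\Xi\,\omega_0(A)\,\Xi^{-1}
\]
is an involution of the algebra of operators. Since $\overline\Gamma(Y)$ commutes with $\varrho(\cH)$, we have $\omega(T_i)=T_i^{-1}$ and $\omega(\sX^\mu)=\sY^\mu$.

It remains to see that $\omega$ preserves $i$-regularity. By Proposition \ref{prop:slopes}, applied to each entry, the map $A\mapsto\Xi_i\,\omega_0(A)\,\Xi_i^{-1}$ does so. Moreover
\[
\Xi=K_i\cdot\Psi_i\,\overline{G_i}(Y)^{-1}\Psi_i^{-1}\cdot\Xi_i .
\]
The first two factors and their inverses are $i$-regular, by Proposition \ref{prop:factor} and Lemma \ref{lem:theta-i}.
\end{proof}

\subsection{Triangularity of the double coset basis}
Let $A\in\HH$. In $1\cdot A$, replace $Y^\nu$ by $t^{-\langle\nu,\rho^\vee\rangle}\pi^\nu$ and expand each $T_w$ by \eqref{eq:DL}. The result is a formal sum $[A]=\sum_yb_y\,y$ whose coefficients are series in $X$. By Lemma \ref{lem:shifts}, only elements $y\in\cW_\cT$ occur.

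For each $i$, the $b_y$ lie in the ring of formal sums, over a bounded set of $i$-strings, of elements of $X^\mu\KK(X^{-\alpha_i})$. The reflection $s_i$ acts on this ring, compatibly with its action on the rational functions in \eqref{eq:step}. The definition of $i$-regularity then gives
\begin{equation}\label{eq:symbol}
[T_iA]=T_i[A].
\end{equation}

\begin{Proposition}\label{prop:tri}
For $x\in\cW_\cT$, the sum $[\theta(T_x)]$ has the form \eqref{eq:main}. If $x\in W\pi^\lambda W$ with $\lambda$ dominant, then every $y=\pi^\nu w$ that occurs has $\nu^+\le\lambda$.
\end{Proposition}

\begin{proof}
Write $[\theta(T_x)]=\sum_yb_{x,y}\,y$. The $b_{x,y}$ are power series by \eqref{eq:Psi}. Since $T_x\in HY^\lambda H$, the $Y$-exponents of $\theta(T_x)$ are at most $\lambda$. So the last assertion follows from Lemma \ref{lem:shifts}. Given this, the inequality for $\ell_1$ implies the one for $\ell_\varepsilon$. It therefore suffices to prove the following for each $y=\pi^\nu w$:
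\begin{quote}
$b_{x,y}=0$ for all $x\ne y$ with $\ell_1(x)\le\ell_1(y)$, and $b_{y,y}=t^{-\ell_1(y)}\prod_{z\in\Inv(y)}c(z)$.
\end{quote}

First let $\nu$ be dominant. Give $X^\mu Y^{\nu'}\otimes T_v$ the degree $\deg(Y^{\nu'}T_v)$. Since $D\in\cG$, and since $n\ge1$ for every slope in $F$, the operators $F^{\pm1}-1$ strictly lower the degree. By (H2) and Lemma \ref{lem:deg}, $\varrho(T_x)$ raises it by at most $\ell_1(x)$. Hence
\[
1\cdot\theta(T_x)=\Gamma(X)\bigl(1\cdot\varrho(T_x)\bigr)\Gamma(X)^{-1}+(\text{terms of degree}<\ell_1(x)).
\]
Only the terms $Y^\nu\otimes T_v$ with $v\ge w$ contribute to $b_{x,y}$. By (H1) their degree is at least $\ell_1(y)$, with equality only for $v=w$. The vanishing now follows from Lemma \ref{lem:deg}. For $x=y$ we get
\[
b_{y,y}=t^{-\ell_1(y)}\,\frac{\Gamma}{\pi^\nu(\Gamma)}\prod_{\beta\in\Phi_+,\ w^{-1}\beta<0}c\bigl(\pi^\nu X^{-\beta}\bigr).
\]
By \eqref{eq:gamma}, $\Gamma/\pi^\nu(\Gamma)$ is the product of the $c(q_\beta^nX^{-\beta})$ with $\beta\in\Phi_+$ and $0\le n<\langle\nu,\beta^\vee\rangle$. So $b_{y,y}$ is as claimed.

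In general we use induction on $|\nu^+-\nu|$. Choose $i$ with $\langle\nu,\alpha_i^\vee\rangle<0$. Then $y'=s_iy$ has length $\ell_1(y)+1$, and the claim holds for $y'$. Group the elements of $\cW_\cT$ into pairs $x$ and $x'=s_ix$ with $T_{x'}=T_iT_x$. Put $c=c(X^{-\alpha_i})$. Since $T_i^{-1}=cs_i+t-c$, formula \eqref{eq:symbol} gives
\[
c\,s_i(b_{x,y})=t\,b_{x',y'}-(1-c)\,b_{x,y'},\qquad
c\,s_i(b_{x',y})=b_{x,y'}-(t-c)\,b_{x',y'} .
\]
If $\ell_1(x')\le\ell_1(y)$, the right side of the second formula vanishes. If $\ell_1(x)\le\ell_1(y)$, then $b_{x,y'}=0$, and $b_{x',y'}=0$ unless $x=y$. For $x=y$ we get $c\,s_i(b_{y,y})=t\,b_{y',y'}$. This is the claimed value, because $\Inv(y')=\{X^{-\alpha_i}\}\sqcup s_i\Inv(y)$.
\end{proof}

\section{The basic representation and nonsymmetric Macdonald series}

\subsection{Vector-valued series}
Let $\cN$ be the space of series $\phi=\sum\phi_\mu X^\mu$ with bounded support, whose coefficients $\phi_\mu$ are linear forms on $H$. Call an operator $A$ \emph{rational} if, for all $h$ and $\mu$, the coefficient of $X^\mu$ in $h\cdot A$ is a finite sum $\sum f_j(Y)\otimes h_j$. Here each $f_j$ must be a rational function whose denominator is a product of factors $1-q^rY^{-\beta}$ with $\beta>0$.

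The shift $Y^{-\beta}$ multiplies the monomial $X^\mu$ by $q^{(\beta,\mu)}t^{|\beta|}$. So $f_j(Y)$ acts on monomials, and its expansion converges $t$-adically to this action. Rational operators therefore act on $\cN$: if $h\cdot A=\sum d_j\otimes h_j$, then
\[
(A\phi)(h)=\sum d_j\bigl(\phi(h_j)\bigr).
\]

Let $F_{<1}$ and $F_{\le1}$ be the parts of the product $F$ with slopes $<1$ and $\le1$. In both, each coefficient of a power of $X$ is a polynomial in $Y$. By Section \ref{sec:torus},
\begin{equation}\label{eq:self}
F=F_{\le1}\,\gamma F\gamma^{-1}=F_{<1}\,\gamma\,D(X)F\,\gamma^{-1}.
\end{equation}
Write $F=\sum X^{-\beta}F_\beta$. The first equality expresses $(1-q^{-(\beta,\beta)/2}Y^{-\beta})F_\beta$ as a combination of the $F_{\beta'}$, $\beta'<\beta$, with polynomial coefficients. So $F$ is rational. Hence so are $\Psi^{\pm1}$ and $\theta(k)$, $k\in\cH$.

Define an embedding $\iota:M\to\cN$ by $\iota(f)(h)=h(f)$. It intertwines the actions of $H$, and $\sX^\mu\iota(f)=\iota(X^\mu f)$. Let $\cN_i$ be the set of $\phi\in\cN$ whose part on each $i$-string is a map of left $H_i$-modules from $H$ to the Laurent polynomials.

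\begin{Lemma}\label{lem:iota}
We have $\iota(M)=\bigcap_i\cN_i$. If $\lambda$ is dominant and the exponents of $\iota(f)$ are at most $\lambda$, then $f$ is supported in $\Pi(\lambda)$.
\end{Lemma}

\begin{proof}
Clearly $\iota(M)\subset\cN_i$. Let $\phi\in\bigcap\cN_i$ have support $\Sigma$. Let $\nu\in\Sigma$ with $\langle\nu,\alpha_i^\vee\rangle<0$. By \eqref{eq:DL}, $s_i\phi(h)$ is, on each $i$-string, a combination of $\phi(h)$ and $\phi(T_ih)$ whose coefficients are power series in $X^{-\alpha_i}$. So the $i$-string of $\nu$ contains some $\nu'\in\Sigma$ with $\nu'\ge s_i\nu>\nu$. Then $\nu$ lies between $\nu'$ and $s_i\nu'$.

Since $\Sigma$ is bounded, repeating this step leads to a dominant $\kappa\in\Sigma$ with $\nu\in\Pi(\kappa)$. Hence $f=\phi(1)$ lies in $M$, and $\phi=\iota(f)$. The last claim follows as well.
\end{proof}

For dominant $\lambda$, let $I_\lambda$ be the space of linear forms $\vartheta$ on $H$ such that $\vartheta(T_jh)=t^{-1}\vartheta(h)$ whenever $s_j\lambda=\lambda$. By \eqref{eq:lead}, the map $f\mapsto\iota(f)_\lambda$ sends the series supported in $\Pi(\lambda)$ onto $I_\lambda$. It records exactly the coefficients of $f$ on $W\lambda$.

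\begin{Proposition}\label{prop:poly}
For $\vartheta\in I_\lambda$ we have $\Psi(\vartheta X^\lambda)=\iota(E(\vartheta))$, for a series $E(\vartheta)$ supported in $\Pi(\lambda)$. Every element of $M$ is uniquely a sum $\sum_\lambda E(\vartheta_\lambda)$, $\vartheta_\lambda\in I_\lambda$, over a bounded set of dominant $\lambda$.
\end{Proposition}

\begin{proof}
Let $\nabla=\Psi\gamma\Psi^{-1}$ and $\nabla_i=\Psi_i\gamma\Psi_i^{-1}$, acting on $\cN$. A series $\phi$ lies in $\cN_i$ exactly when, on each $i$-string, $\phi(e_+H)\subset\Lambda$ and $\phi(e_-H)\subset u\Lambda$. These two spaces have the bases \eqref{eq:rogers}, which consist of eigenvectors of $\Psi_\pm\gamma\Psi_\pm^{-1}$. So $\nabla_i$ preserves $\cN_i$.

By \eqref{eq:self}, $\nabla=\Gamma(X)F_{\le1}\gamma\,\Gamma(X)^{-1}$, and there is a similar formula for $\nabla_i$. Rearranging as in \eqref{eq:factor} gives
\[
\nabla=G_i(X)\prod_{v\le(1,1)}K_{i,v}\cdot\nabla_i\cdot G_i(X)^{-1}.
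\]
The operators on the two sides of $\nabla_i$ are $i$-regular. Because the slopes are at most $1$, each has only finitely many non-zero $i$-components with a given string of $X$-exponents. Since $\cA_i$ preserves Laurent polynomials, these operators preserve $\cN_i$. By Lemma \ref{lem:iota}, $\nabla$ preserves $\iota(M)$.

Choose $f$ supported in $\Pi(\lambda)$ with $\iota(f)_\lambda=\vartheta$. For $\mu<\lambda$ we have $\gamma_\mu\ne\gamma_\lambda$, as the powers of $t$ differ. By Lemma \ref{lem:iota}, there are series $f_n$ supported in $\Pi(\lambda)$ with
\[
\iota(f_n)=\prod_{\mu<\lambda,\ |\lambda-\mu|\le n}\frac{\nabla-\gamma_\mu}{\gamma_\lambda-\gamma_\mu}\,\iota(f).
\]
The right side agrees with $\Psi(\vartheta X^\lambda)$ at all exponents $\mu$ with $|\lambda-\mu|\le n$. So the coefficients of $f_n$ stabilize, and the limit is $E(\vartheta)$. The last assertion follows by subtracting leading orbits one at a time.
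\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} and Theorem \ref{thm:B}(3)]
Let $\lambda$ be dominant. Consider the subalgebra of $\cH_P$ generated by all $Y^\nu$ and by the $T_j$ with $s_j\lambda=\lambda$. By \eqref{eq:bernY}, it has a character given by
\[
Y^\nu\mapsto q^{-(\nu,\lambda)}t^{-\langle\nu,\rho^\vee\rangle},\qquad T_j\mapsto t^{-1}.
\]
Let $N_\lambda$ be the induced right $\cH_P$-module. By the definition of $\varrho$, the subspace $I_\lambda X^\lambda\subset\cN$ is stable under $\varrho(\cH)$, and it is the dual of $N_\lambda$. By Proposition \ref{prop:poly}, $\theta(\cH)$ therefore preserves $\iota(M)$. This defines the action on $M$ and proves Theorem \ref{thm:B}(3).

The element $k\in\cH$ sends $f$ to $(\theta(k)\iota(f))(1)$. This is $[\theta(k)]$ applied to $f$, and the sum converges because $\theta(k)$ is rational. So \eqref{eq:main} follows from Proposition \ref{prop:tri}.

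Suppose $k=\sum Y^\nu h_\nu$ acts by zero. If $\lambda$ is regular dominant, then $I_\lambda$ contains all linear forms on $H$, so $\sum q^{-(\nu,\lambda)}t^{-\langle\nu,\rho^\vee\rangle}h_\nu=0$. Since the form is non-degenerate, linear independence of characters gives $k=0$.
\end{proof}

\subsection{The limit $q\to\infty$}
Let $R\subset\KK$ be the ring of functions regular at $q=\infty$. We write $\equiv$ for congruence, coefficient by coefficient, modulo its maximal ideal. The coefficients of a linear form on $H$ are its values on the $T_w$.

\begin{Lemma}\label{lem:orth}
Let $\mu<\lambda$ be dominant. Then $X^\mu$ does not occur in $S(X)^{-1}\iota(X^\lambda)$.
\end{Lemma}

\begin{proof}
We have $\iota(X^\lambda)(h)=\sum_w\co(hw^{-1})X^{w\lambda}$, a finite sum for each $h$. By \eqref{eq:DL} and induction on $\ell(w)$, we can write $w^{-1}=\sum_vT_vr_{w,v}$, where $r_{w,v}$ is a power series in the $X^{-\beta}$ with $\beta\in\Phi_+$ and $w^{-1}\beta<0$. The operator $S(X)$ commutes with $H$ and sends the linear form $\tr$ to $\co$. Hence
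\[
\bigl(S(X)^{-1}\iota(X^\lambda)\bigr)(h)=\sum_{w,v}\tr(hT_v)\,r_{w,v}X^{w\lambda}.
\]
Every exponent $\mu$ of $r_{w,v}X^{w\lambda}$ satisfies $w^{-1}\mu\ge\lambda$. If $\mu$ is dominant, then $\mu\ge w^{-1}\mu\ge\lambda$.
\end{proof}

\begin{Proposition}\label{prop:limit}
Let $\lambda$ be dominant and $\vartheta=\iota(X^\lambda)_\lambda$. Then $E(\vartheta)\equiv X^\lambda$.
\end{Proposition}

\begin{proof}
Put $E=E(\vartheta)$ and
\[
\phi=D(X)\Gamma(X)^{-1}\iota(E)=D(X)F(\vartheta X^\lambda),\qquad\phi^0=S(X)^{-1}\iota(X^\lambda).
\]
Suppose $E\not\equiv X^\lambda$. Let $\mu$ be a maximal dominant coweight such that some coefficient of $E-X^\lambda$ on $W\mu$ is not in the maximal ideal of $R$. Then $\mu<\lambda$. The coefficients of $\iota(E-X^\lambda)$ at all $\nu>\mu$ are $\equiv0$, and by \eqref{eq:lead} the one at $\mu$ is not. By Proposition \ref{prop:D}(3) and Lemma \ref{lem:orth},
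\[
\phi_\nu\equiv\phi^0_\nu\quad(\nu>\mu),\qquad\phi_\mu\not\equiv0 .
\]

The second equality in \eqref{eq:self} gives $\gamma_\lambda\phi=D(X)F_{<1}\gamma\phi$. Take the coefficient of $X^\mu$ and divide by $\gamma_\mu$. Write $D=\sum D_\beta Z^{-\beta}$. We find that $(\gamma_\lambda/\gamma_\mu-1)\phi_\mu$ is a finite sum of terms
\[
q^e\,t^{e'}D_{\beta_r}\cdots D_{\beta_1}\phi_{\nu_1},\qquad r\ge1 .
\]
Each term comes from a chain $\lambda\ge\nu_1>\dots>\nu_{r+1}=\mu$ and slopes $1>\sigma_1>\dots>\sigma_r\ge0$, where $\nu_k-\nu_{k+1}$ is a positive multiple of $\beta_k$.

If $v$ has slope $\sigma$ and $Z_v^{-\beta}$ carries $X^\nu$ to a multiple of $X^{\nu'}$, then the exponent of $q$ in this multiple is $\sigma\bigl((\nu,\nu)-(\nu',\nu')\bigr)/2$. Including the factor $\gamma_{\nu_1}/\gamma_\mu$ and summing by parts, we get
\[
e=-\frac12\sum_{k=1}^r(\sigma_{k-1}-\sigma_k)\bigl((\nu_k,\nu_k)-(\mu,\mu)\bigr),\qquad\sigma_0=1 .
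\]
By Lemma \ref{lem:norm}, $e\le0$. Terms with $e<0$ are $\equiv0$.

If $e=0$, then all the $\nu_k$ are dominant and have the same norm. If moreover $\nu_1\ne\lambda$, then $\phi_{\nu_1}\equiv0$ by Lemma \ref{lem:orth}. Suppose instead that $\nu_1=\lambda$, so that $\phi_{\nu_1}=\vartheta$. By Lemma \ref{lem:norm}, applied to $\nu_2\le\nu_1$, the coweight $-\beta_1$ is dominant and $\lambda$ is fixed by $s_j$ for $j\in\supp\beta_1$. Since $D\in\cG$, it follows that $D_{\beta_1}\vartheta=\chi(D_{\beta_1})\vartheta$, where $\chi(T_w)=t^{-\ell(w)}$. Now $\iota(1)=\chi$, so Lemma \ref{lem:orth} for the coweight $0$ gives $\chi(D_{\beta_1})\equiv0$.

Thus all terms are $\equiv0$. By Lemma \ref{lem:norm}, $\gamma_\lambda/\gamma_\mu$ is $t^{-|\lambda-\mu|}$ times a non-positive power of $q$. So $\gamma_\lambda/\gamma_\mu-1$ is a unit of $R$. Hence $\phi_\mu\equiv0$, a contradiction.
\end{proof}

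\begin{proof}[Proof of Theorem \ref{thm:C}]
The right module $N_\lambda$ has basis $1\otimes T_u^*$, $u\in W^\lambda$. We construct vectors $n_u$ on which $Y^\nu$ acts by $q^{-(\nu,u\lambda)}t^{-\langle u^{-1}\nu,\rho^\vee\rangle}$. Let $n_1=1\otimes1$. Every other element of $W^\lambda$ can be written as $s_iu$, with $u\in W^\lambda$ shorter and $(u\lambda,\alpha_i)>0$. Choose such an expression, let $a$ be the eigenvalue of $Y^{-\alpha_i}$ on $n_u$, and put
\[
n_{s_iu}=n_uT_i-\frac{t^{-1}-1}{1-a}\,n_u .
\]
By \eqref{eq:bernY} this vector has the required eigenvalues. The $n_u$ are unitriangular in the given basis. Since $a$ contains a positive power of $q$, we have $n_u\equiv1\otimes T_u^*$.

Define $\vartheta_u\in I_\lambda$ by $\vartheta_u(n_v)=t^{-\ell(u)}\delta_{u,v}$, and put $E_{u\lambda}=E(\vartheta_u)$. This is an eigenvector with the stated eigenvalues. By \eqref{eq:lead}, its part on $W\lambda$ is $\sum_vk_vX^{v\lambda}$. Here $k_u=1$, and the other $k_v$ are $\equiv0$ and vanish unless $\ell(v)>\ell(u)$. By Proposition \ref{prop:poly}, every element of $M$ is uniquely a sum $\sum a_\mu E_\mu$ over a $W$-bounded set. The eigenvalues distinguish the $E_\mu$, so $E_\mu$ is unique.

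Let $\vartheta$ be as in Proposition \ref{prop:limit}. Then $\vartheta_u=\sum_vk_v\,T_v\vartheta$, since $X^{v\lambda}$ is the only term of $T_v(X^\lambda)$ on $W\lambda$. The map $E$ commutes with $H$, and each coefficient of $E(\vartheta')$ depends on finitely many values of $\vartheta'$. Therefore
\[
E_{u\lambda}=\sum_vk_vT_v\bigl(E(\vartheta)\bigr)\equiv T_u(X^\lambda).
\]
Finally, (H1) and (H2) give $T_{u\pi^\lambda}=t^{-\langle\lambda,\rho^\vee\rangle}\,\overline{T_u}\,Y^\lambda$. So $\omega(T_{u\pi^\lambda})=t^{\langle\lambda,\rho^\vee\rangle}T_u\sX^\lambda$, which gives the last equality.
\end{proof}

\section{Comparison with finite type, and two questions}\label{sec:finite}

\begin{Proposition}
Let $\bG$ be semisimple. Then $M$ is Cherednik's basic representation, $\HH$ is his DAHA, and the $E_\mu$ are the nonsymmetric Macdonald polynomials.
\end{Proposition}

\begin{proof}
Here $W$-bounded sets are finite, so $M=\KK[P]$. Also $\cW_\cT$ is an extended affine Weyl group, with length function $\ell_1(x)=|\Inv(x)|$. By Proposition \ref{prop:tri}, every $y$ in \eqref{eq:main} lies in the same coset of the affine Weyl group as $x$.

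If $\ell_1(x)=0$, it follows that $T_x$ acts by $x$. If $x$ is an affine simple reflection and $\Inv(x)=\{z\}$, then $T_x$ acts by $t^{-1}c(z)x+b$ for some series $b$. Since $\Pi(0)=\{0\}$, we have $E_0=1$, and $\cH$ acts on it by $\chi$. Hence $b=t^{-1}(1-c(z))$.

These are the defining formulas of the basic representation \cite{cher,mac}. By Theorem \ref{thm:B}(1), the $\sX^\mu\theta(T_x)$ are a basis of $\HH$, and by \eqref{eq:main} they act by linearly independent operators. So $\HH$ is the algebra of operators on $\KK[P]$ generated by the affine Hecke algebra and the multiplication operators, which is the DAHA. The $E_\mu$ are the joint eigenfunctions of its Cherednik operators.
\end{proof}

In finite type, expanding a reduced word shows that only elements $y\le x$ of the Bruhat order occur in \eqref{eq:main}. In general we have proved triangularity only for the two length functions. Both increase strictly along the Bruhat order of \cite{bkp}, by \cite{mut,mo}.

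\begin{Question}
For infinite-dimensional $\bG$, is $b_{x,y}\ne0$ exactly when $y\le x$ in the Bruhat order?
\end{Question}

In finite type the $b_{x,y}$ are also localizations of equivariant $K$-theory classes attached to Schubert cells. Our construction is algebraic and gives no such interpretation.

\begin{Question}
For a suitable choice of $D$, are the $b_{x,y}$ computed by the equivariant $K$-theory of the transversal slices conjectured in \cite{mut2}?
\end{Question}

\begin{thebibliography}{99}
\bibitem{bgr} N. Bardy-Panse, S. Gaussent and G. Rousseau, \emph{Iwahori-Hecke algebras for Kac-Moody groups over local fields}, Pacific J. Math. 285 (2016).
\bibitem{bkp} A. Braverman, D. Kazhdan and M. Patnaik, \emph{Iwahori-Hecke algebras for $p$-adic loop groups}, Invent. Math. 204 (2016).
\bibitem{cher2} I. Cherednik, \emph{Difference-elliptic operators and root systems}, Int. Math. Res. Not. (1995).
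\bibitem{cher} I. Cherednik, \emph{Double affine Hecke algebras}, London Math. Soc. Lecture Note Ser. 319, Cambridge Univ. Press, 2005.
\bibitem{dlm} D. Davis, I. Losev and C. Morton-Ferguson, \emph{A bar operation on the double affine Hecke algebra}, arXiv:2609.23866.
\bibitem{deo} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings. I}, Invent. Math. 79 (1985).
\bibitem{ek} P. Etingof and A. Kirillov, Jr., \emph{On the affine analogue of Jack's and Macdonald's polynomials}, arXiv:hep-th/9403168.
\bibitem{gg} H. Garland and I. Grojnowski, \emph{Affine Hecke algebras associated to Kac-Moody groups}, preprint, 1995.
\bibitem{gm} A. Garsia and A. Mellit, \emph{Five-term relation and Macdonald polynomials}, arXiv:1604.08655.
\bibitem{gkv} V. Ginzburg, M. Kapranov and E. Vasserot, \emph{Residue construction of Hecke algebras}, Adv. Math. 128 (1997).
\bibitem{hp} A. H\'ebert and P. Philippe, \emph{On affine Kazhdan-Lusztig $R$-polynomials for Kac-Moody groups}, arXiv:2410.04872.
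\bibitem{ion} B. Ion, \emph{Standard bases for affine parabolic modules and nonsymmetric Macdonald polynomials}, J. Algebra 319 (2008).
\bibitem{kac} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.
\bibitem{ks} M. Kontsevich and Y. Soibelman, \emph{Stability structures, motivic Donaldson-Thomas invariants and cluster transformations}, arXiv:0811.2435.
\bibitem{mac} I. G. Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge Univ. Press, 2003.
\bibitem{vms} M. van Meer and J. Stokman, \emph{Double affine Hecke algebras and bispectral quantum Knizhnik-Zamolodchikov equations}, Int. Math. Res. Not. (2010).
\bibitem{mut} D. Muthiah, \emph{On Iwahori-Hecke algebras for $p$-adic loop groups: double coset basis and Bruhat order}, Amer. J. Math. 140 (2018).
\bibitem{mut2} D. Muthiah, \emph{Double-affine Kazhdan-Lusztig polynomials via masures}, arXiv:1910.13694.
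\bibitem{mo} D. Muthiah and D. Orr, \emph{On the double-affine Bruhat order: the $\varepsilon=1$ conjecture and classification of covers in ADE type}, Algebr. Comb. 2 (2019).
\bibitem{mp} D. Muthiah and A. Pusk\'as, \emph{Pursuing Coxeter theory for Kac-Moody affine Hecke algebras}, arXiv:2406.14447.
\bibitem{rsv} E. Rains, Y. Sun and A. Varchenko, \emph{Affine Macdonald conjectures and special values of Felder-Varchenko functions}, arXiv:1610.01917.
\bibitem{shi} J. Shiraishi, \emph{Affine screening operators, affine Laumon spaces and conjectures concerning non-stationary Ruijsenaars functions}, J. Integrable Syst. 4 (2019).
\end{thebibliography}

\end{document}
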